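# Liouville quantum gravity from submatrices of Wigner random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exponential of the height function formed by the spectra of nested submatrices of a real symmetric or Hermitian Wigner matrix converges to the Liouville quantum gravity measure, in the whole subcritical range. The same measure is the limit of the set where the height is atypically large. Different nested sequences produce the exponentials of Borodin's correlated Gaussian Free Fields. We also obtain universal multi-level Fisher–Hartwig asymptotics and the leading order of the maximal height.

## Introduction

The eigenvalues of the top left corners of a Wigner matrix interlace, and so they define a random stepped surface. Borodin [B] showed that its fluctuations, tested against polynomials, converge to the two-dimensional Gaussian Free Field (GFF). Such a statement sees only the largest scale. The thick points of the GFF, its extremes, and its exponential, the Liouville quantum gravity (LQG) measure of [K], [DS], come from all scales together and from events of polynomially small probability. We show that the eigenvalue surface, with no smoothing, has this geometry too.

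One-dimensional multiplicative chaos is known to arise from invariant ensembles, see e.g. [W], [BWW], [CFLW], [LN]. The leading order of the maximum for a single Wigner matrix was found in [BLZ]. In two dimensions the closest results are those of Bourgade–Falconet [BF] and Keles [Ke], who derive LQG from the unitary Brownian motion and the Hermitian Ornstein–Uhlenbeck process using their determinantal structure. For non-Hermitian matrices see [BDHK], [CL]. For submatrices our statements appear to be new even for GUE. They hold in both symmetry classes, and the entries may be discrete.

The proof adds the rows one at a time. The complex coordinate of [B] labels straight lines along which the argument of the characteristic polynomial is almost a martingale. This handles all rows but the last few, and we show that those remember the preceding matrix only through one equidistributed phase.

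Several ideas are borrowed. Characteristics are a familiar tool in continuous time, see [SW], [Bo], and a martingale in the dimension is used for circular ensembles in [LN]. Coupling followed by averaging over a Gaussian shift is the strategy of [BEYY] for Dyson Brownian motion. Bounding eigenvector overlaps by a trace with two resolvents comes from [CES]. Local limits of corners are studied in [H], [Hi].

We do not treat the critical parameter or the edge of the spectrum.

## Wigner matrices

Let $X=[X(i,j)]_{i,j\ge1}$ be real symmetric ($\beta=1$) or Hermitian ($\beta=2$), with independent centered entries on and above the diagonal. The diagonal entries are copies of $Y$, and those above the diagonal are copies of $Z$. As in [B], all moments are finite and
$$\mathbb EY^2=2/\beta,\qquad \mathbb E|Z|^2=1,\qquad \mathbb E|Z|^4=1+2/\beta .$$
For $\beta=2$ we include the customary condition $\mathbb EZ^2=0$. The principal submatrix indexed by a finite set $B$ is denoted by $X(B)$.

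## The height function

Let $L$ be a large parameter and let $\mathbf a=(a_n)_{n\ge1}$ be a sequence of distinct natural numbers, possibly depending on $L$. Put $\mathbf a[y]=\{a_n:n\le y\}$. For $z$ in the upper half-plane $\mathbb H$, call $n=[L|z|^2]$ the *level* of $z$. Let $\mathcal N(z)$ be the number of eigenvalues of $X(\mathbf a[n])$ that are $\ge 2\sqrt L\,\Re z$.

We call $z$ a *level point* if $L|z|^2$ is an integer. For such $z$, with $\varphi=\arg z$, the centered height is
$$h(z)=\sqrt\beta\,\bigl(\pi\mathcal N(z)-n(\varphi-\sin\varphi\cos\varphi)\bigr).$$
The subtracted term is the prediction of the semicircle law. For any other $z$ we use the value at the level point with the same level and real part. For large $L$ this defines $h$ on any given compact subset of $\mathbb H$.

## Correlated Gaussian Free Fields

A family of sequences $\{\mathbf a_i\}_{i\in I}$ is *good* if all the limits $\alpha_{ij}(y,y')=\lim L^{-1}|\mathbf a_i[yL]\cap\mathbf a_j[y'L]|$ exist. By [B, Proposition 1], there are then centered, jointly Gaussian fields $\mathfrak h_i$ on $\mathbb H$ with
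$$\mathbb E\,\mathfrak h_i(z)\mathfrak h_j(w)=\ln\left|\frac{\alpha_{ij}(|z|^2,|w|^2)-zw}{\alpha_{ij}(|z|^2,|w|^2)-z\bar w}\right| .$$
We have multiplied the fields of [B] by $\sqrt{2\pi}$. Each $\mathfrak h_i$ is a GFF, with covariance $G(z,w)=\ln|(z-\bar w)/(z-w)|$.

Set $\Omega(x,y)=x/2+\mathrm i\sqrt{y-x^2/4}$. By [B, Theorem 2'], for polynomials $P$ and $n=yL+O(1)$,
$$\pi\sqrt\beta\,(1-\mathbb E)\operatorname{Tr}P\bigl(L^{-1/2}X(\mathbf a_i[n])\bigr)\longrightarrow\int_{-2\sqrt y}^{2\sqrt y}P'(x)\,\mathfrak h_i(\Omega(x,y))\,dx \tag{1}$$
in distribution, jointly in $i,y,P$.

## Liouville measure

For a GFF $\mathfrak h$ and $|\gamma|<2$, the LQG measure $\mu^\gamma$ is the limit of $\exp(\gamma\mathfrak h_\epsilon-\frac{\gamma^2}2\mathbb E\mathfrak h_\epsilon^2)\,d^2z$, where $\mathfrak h_\epsilon$ is a mollification of $\mathfrak h$. We use the following facts, see [BP, Chapters 2 and 3]. The measure is a function of $\mathfrak h$, and it almost surely charges every nonempty open set. For $f\in C_c(\mathbb H)$, the variable $\mu^\gamma(f)$ is in $L^p$ when $1\le p<4/\gamma^2$. Finally, for $u\in C_c^\infty(\mathbb H)$,
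$$\mathbb E\Bigl[\mu^\gamma(f)\,e^{(\mathfrak h,u)-\frac12\mathbb E(\mathfrak h,u)^2}\Bigr]=\int f\,e^{\gamma Gu}\,d^2z. \tag{2}$$

## Main results

**Theorem 1.** *Let $\{\mathbf a_i\}_{i\in I}$ be a good family with height functions $h_i$, and let $0<|\gamma|<2$. As $L\to\infty$, both random measures*
$$\frac{e^{\gamma h_i(z)}}{\mathbb E\,e^{\gamma h_i(z)}}\,d^2z\qquad\text{and}\qquad\frac{\mathbf 1\{h_i(z)/\gamma\ge\ln L\}}{\mathbb P\{h_i(z)/\gamma\ge\ln L\}}\,d^2z$$
*converge to the LQG measure $\mu_i^\gamma$ of $\mathfrak h_i$. That is, their integrals against functions from $C_c(\mathbb H)$ converge in finite dimensional distributions, jointly over $i$, $\gamma$, the test functions and the two measures, and jointly with (1).*

The next statement has no restriction on the exponents.

**Theorem 2.** *There is a function $c_\beta(\gamma,\varphi)>0$, independent of the laws of $Y$ and $Z$, with the following property. Fix a compact $K\subset\mathbb H$, $\kappa>0$, and $\gamma_1,\dots,\gamma_d\in\mathbb R$. For some $\varepsilon>0$, uniformly over level points $z_j\in K$ whose levels $n_j$ differ pairwise by at least $L^\kappa$,*
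$$\mathbb E\prod_{j=1}^de^{\gamma_jh(z_j)}=(1+O(L^{-\varepsilon}))\prod_{j=1}^dc_\beta(\gamma_j,\arg z_j)\,n_j^{\gamma_j^2/2}\prod_{i<j}\left|\frac{z_i-\bar z_j}{z_i-z_j}\right|^{\gamma_i\gamma_j}.$$

The constant $c_2$ is evaluated in Proposition 9.

**Corollary 3.** *For a compact $K\subset\mathbb H$ with nonempty interior, $\sup_Kh/\ln L\to2$ and $\inf_Kh/\ln L\to-2$ in probability.*

Thus the largest bulk error in the semicircle law over all corners is asymptotically $\frac2{\pi\sqrt\beta}\ln L$ eigenvalues. This is $\sqrt2$ times the one-matrix value of [BLZ].

## Conventions

All estimates are uniform over a compact $K\subset\mathbb H$, which we enlarge when needed. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(L^{-D})$ for every $D$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le L^\epsilon b$ w.o.p. for every $\epsilon>0$.

Suppose that the $L^2$ norm of a variable is bounded by a power of $L$. Then the complement of an overwhelming event contributes $O(L^{-D})$ to its expectation and, w.o.p., to any of its conditional expectations. Lemma 4(b) supplies such bounds for the exponentials below, and we discard these contributions without further comment.

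Let $v$ be a column of off-diagonal entries of $X$, or a standard Gaussian vector (real or complex according to $\beta$). For a matrix $B$ independent of $v$, the conditional $L^p$ norm of $v^*Bv-\operatorname{Tr}B$ is at most $C_p\|B\|_{HS}$, see [BS, Lemma B.26]. The same bound holds for bilinear forms in two independent vectors.

## Adding one row

We consider two matrix processes $H_0,H_1,\dots$, with $R_j(w)=(w-H_j)^{-1}$. Expectation given the past up to step $j$ is denoted by $\mathbb E_j$.

**(I)** $H_j=\sqrt L\,X(\mathbf a[n_0+j])$, conditioned on $H_0$. If $v$ and $Y$ form the next column of $X$, set
$$s_j(w)=w/L-\operatorname{Tr}R_j(w),\qquad S_j(w)=w/L-Y/\sqrt L-v^*R_j(w)v.$$

**(II)** $H_{j+1}=H_j+vv^*/b$, where $b\ne0$ is real and $v$ is a fresh standard Gaussian vector. Set $s_j=b-\operatorname{Tr}R_j$ and $S_j=b-v^*R_jv$.

In both cases $\det(w-H_{j+1})/\det(w-H_j)$ is a constant multiple of $S_j(w)$. Hence
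$$s_{j+1}=s_j-S_j'/S_j. \tag{3}$$
Drop the index $j$, and put $\xi=s-S$ and $\eta=\Im w>0$. Then $\mathbb E_j\xi=0$, and the identity $\Im R=-\eta|R|^2$ gives
$$|s'|\le\frac{\Im s}\eta,\quad |s''|\le\frac{2\Im s}{\eta^2},\quad |S'|\le\frac{\Im S}\eta,\quad \mathbb E_j|\xi|^{2p}\le C_p\Bigl(\frac{\Im s}\eta\Bigr)^p,\quad\mathbb E_j|\xi'|^2\le\frac{C\Im s}{\eta^3}. \tag{4}$$

Given $\zeta\in K$, $E\in\mathbb R$ and a real $k_0\ge2$, we move $w$ towards $E$ along a line:
$$k_j=k_0-j,\qquad w_j=E-k_j/\zeta,\qquad\Lambda_j=s_j(w_j)-\zeta .$$
Note that $\Im w_j=k_j\Im\zeta/|\zeta|^2\asymp k_j$. For process (I) and integer $k_0$ we also set
$$\psi_j=\Im\bigl(\operatorname{Tr}\ln(w_j-H_j)-w_j^2/2L+k_j\ln\zeta\bigr),\qquad j<k_0,$$
and we let $\psi_{k_0}$ be $\pi$ times the number of eigenvalues of $H_{k_0}$ that are $\ge E$.

**Lemma 4.** *For every $r>0$ there is $C_r$ such that the following holds.*

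*(a) If $t\ge C(1+k_0|\Lambda_0|)$, then outside an event of probability $k_0^{C_r}e^{-rt}$ we have $k_j|\Lambda_j|\le t$ for all $j$ with $k_j\ge Ct$.*

*(b) For process (I), if $k_0+|E|=O(L)$ and $k_0|\Lambda_0|\le1$, then $\mathbb E\exp(r\max_{j\le k_0}|\psi_j-\psi_0|)\le k_0^{C_r}$.*

*Proof.* Let $\tau$ be the first $j$ with $k_j|\Lambda_j|>t$ or $k_j<C_0t$, where $C_0$ is large. Fix $j<\tau$, write $k=k_j$, and evaluate $s=s_j$, $S$, $\xi$ at $w_{j+1}$. Then $s=\zeta+\Lambda_j+O(1/k)$, so $\Im s\asymp|s|\asymp1$. Put
$$\Delta=S'/S-s'/s=(\xi S'/S-\xi')/s.$$
By (4), $|\Delta|\le C/k$, $\mathbb E_j|\Delta|^2\le Ck^{-3}$, and $\mathbb E_j\Delta=\mathbb E_j(\xi\Delta)/s=O(k^{-2})$. By (3) and Taylor's formula,
$$\Lambda_{j+1}=(1+c_j)\Lambda_j-\Delta+O(k^{-2}),\qquad c_j=\frac{s'}{\zeta s}.$$
The first bound in (4) gives $|c_j|\le1/k+Ct/k^2$. Therefore $\prod_{l<i<j}(1+|c_i|)\le Ck_l/k_j$ for $j\le\tau$. With $N_j=\Lambda_j-\sum_{l<j}c_l\Lambda_l$, Gronwall's inequality yields
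$$k_\tau|\Lambda_\tau|\le k_\tau|N_\tau|+C\sum_{l<\tau}|N_l|.$$

Let $\Xi_i$ be the largest modulus of a partial sum of the terms $2^i(N_{l+1}-N_l)$, over $l<\tau$ with $2^i\le k_l<2^{i+1}$. These terms are bounded, and their conditional means and variances add up to $O(1)$. By the exponential martingale inequality, $e^{r\Xi_i}$ has bounded expectation given the earlier blocks. So $\Xi=\sum\Xi_i$ satisfies $\mathbb Ee^{r\Xi}\le k_0^{C_r}$. Since $|N_l|\le|\Lambda_0|+\sum_{2^{i+1}>k_l}2^{-i}\Xi_i$, we obtain $k_\tau|\Lambda_\tau|\le C(k_0|\Lambda_0|+\Xi)$. This proves (a).

For (b), note that adding a row increases $\Im\operatorname{Tr}\ln(w-H)$ by $\arg S(w)$, and that the $w$-derivative of $\operatorname{Tr}\ln(w-H)-w^2/2L$ is $-s$. Hence for $j<\tau$
$$\psi_{j+1}-\psi_j=\Im\Bigl(\ln\frac S\zeta-\frac{s-\zeta}\zeta+\frac{s'}{2\zeta^2}\Bigr)+O(k^{-2}). \tag{5}$$
This equals $\arg S-\arg s+O(t^2/k^2+1/k)$, and $\sum t^2/k^2\le Ct$. The difference of arguments is bounded and equals $-\Im(\xi/s)+O(|\xi|^2)$, so its conditional mean and variance are $O(1/k)$. Consequently, outside an event of probability $k_0^{C_r}e^{-rt}$,
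$$\max_{j\le\tau}|\psi_j-\psi_0|\le Ct,\qquad k_\tau(1+|s_\tau(w_\tau)|)\le Ct.$$

The rest is deterministic. For $\tau\le j<k_0$ we have $|R_\tau(w_j)|\le C(k_\tau/k_j)|R_\tau(w_\tau)|$, so the resolvent identity gives $k_j|s_\tau(w_j)|\le Ct$. By (3) and (4), $k_j|s_j(w_j)|\le Ct$ as well. For $w=w_j$, sum the relation
$$\arg(w-\lambda)=\pi\mathbf 1_{\lambda\ge E}+\eta\,\Re(w-\lambda)^{-1}+O(\eta^2|w-\lambda|^{-2})$$
over the eigenvalues of $H_j$, and use interlacing. This gives $|\psi_j-\psi_{k_0}|\le Ck_j(1+|s_j(w_j)|)\le Ct$. As $r$ is arbitrary, (b) follows by integration in $t$. $\square$

## The height as a martingale

For $z\in K$, run process (I) from the empty matrix with $\zeta=z$, $E=2L\Re z$ and $k_0=L|z|^2$. Then
$$w_n=Lz+n/z,\qquad\Lambda_0=0,\qquad\psi_0=L|z|^2(\varphi-\sin\varphi\cos\varphi).$$
In particular, $h(z)=\sqrt\beta(\psi_{k_0}-\psi_0)$ at level points.

Lemma 4 implies three facts that are also well known, cf. [BK]. First, for fixed $\varepsilon>0$,
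$$s_n(Lz+n/z)=z+O_\prec(1/k)\qquad\text{if }k=L|z|^2-n\ge L^\varepsilon. \tag{6}$$
Second, $\psi_n-\psi_0\prec1$ and $h(z)\prec1$. Both (6) and the bound on $h$ hold simultaneously for all $z$, by a fine net and the monotonicity of $\mathcal N$ in $\Re z$. Third, the coordinates of unit bulk eigenvectors are $O_\prec(L^{-1/2})$. Indeed, a diagonal entry of $R_n$ equals $1/(LS)$ when the corresponding row is added last, and $S=z+o(1)$ by (4) and (6).

For level points $z,z',z_1,\dots,z_d\in K$ and bounded real $\gamma_1,\dots,\gamma_d$, define
$$g_n(z)=\sqrt\beta\Bigl(\psi_n-\psi_0-\bigl(\tfrac1\beta-\tfrac12\bigr)\arg\bigl(1-\tfrac n{Lz^2}\bigr)\Bigr),\qquad G_n(z,z')=\ln\left|\frac{Lzz'-n}{Lz\bar z'-n}\right|,$$
$$W_n=\exp\Bigl(\sum_i\gamma_ig_n(z_i)-\frac12\sum_{i,j}\gamma_i\gamma_jG_n(z_i,z_j)\Bigr).$$
Note that $W_0=1$ and $|Lzz'-n|\asymp L$. The quantity $G_n(z,z)=\ln(L/k)+O(1)$ increases with $n$, and $G_n(z,z')=G(z,z')$ when $n$ is the level of $z$.

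**Lemma 5.** *Let $n'\le n$ and $k=\min_iL|z_i|^2-n\ge L^\varepsilon$, and let $q$ be real with $|q|\le k^{1/20}$. Then w.o.p.*
$$\mathbb E_{n'}\Bigl[\frac{W_n}{W_{n'}}e^{\mathrm iq(g_n(z_1)-g_{n'}(z_1))}\Bigr]=\omega+O(k^{-1/4}).$$
*Here $\omega$ is nonrandom, $\omega=1$ if $q=0$, and $|\omega|=\exp\bigl(-\frac{q^2}2(G_n-G_{n'})(z_1,z_1)\bigr)$.*

*Proof.* Consider the step from $l$ to $l+1$, and put $k_l=\min_iL|z_i|^2-l$. By (4)–(6), $\xi\prec k_l^{-1/2}$ and
$$\psi_{l+1}-\psi_l=\Im\Bigl(-\frac\xi z+\frac{s'-\xi^2}{2z^2}\Bigr)+O_\prec(k_l^{-3/2}). \tag{7}$$
The assumptions on the second and fourth moments give, for nonreal $w,w'$,
$$\mathbb E_l\,\xi(w)\xi(w')=\frac2\beta\Bigl(\frac1L+\operatorname{Tr}R_l(w)R_l(w')\Bigr)=\frac2\beta\,\frac{s_l(w)-s_l(w')}{w-w'}.$$

Take $w=Lz+(l+1)/z$ and $w'=Lz'+(l+1)/z'$, with $z,z'$ among the $z_i$ and $\bar z_i$. By (3) and (6), $s_l(w)=z+O_\prec(1/k_l)$. This error contributes $O_\prec(k_l^{-2})$ to the divided difference: directly if $|w-w'|\ge ck_l$, and by Cauchy's estimate otherwise. Hence
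$$\mathbb E_l\frac{\xi(w)\xi(w')}{zz'}=\frac{2/\beta}{Lzz'-l}+O_\prec(k_l^{-2}),\qquad\frac{s_l'(w)}{z^2}=\frac1{Lz^2-l}+O_\prec(k_l^{-2}).$$
Substitute this into (7). Up to errors $O_\prec(k_l^{-3/2})$, the increments of the $g_l(z_i)$ have conditional mean zero and conditional covariance $G_{l+1}-G_l$.

Let $V_l$ be the variable under the expectation in the lemma, with $l$ in place of $n$. Expanding the exponential, we find that w.o.p.
$$\mathbb E_lV_{l+1}=\bigl(\omega_l+O(k_l^{-5/4})\bigr)V_l,$$
where $\ln\omega_l$ is the increment of $\mathrm iq\sum_j\gamma_jG_l(z_1,z_j)-\frac{q^2}2G_l(z_1,z_1)$. Iteration for $q=0$ proves that case, and it shows that $\mathbb E_{n'}|V_l|\le C$ for every $q$. Since $|\omega_l|\le1$, a second iteration proves the general case. $\square$

## A local model

Let $m$ be an integer with $L^\varepsilon\le m\le L^{1/1000}$. Put $M=m^{10}$ and $\rho=\Im z/\pi$, where $z\in K$. Let $V$ be a standard Gaussian matrix with $m$ columns and with rows indexed by $|i|\le M$. For $D=\operatorname{diag}(\lambda_i)_{|i|\le M}$ and $b\in\mathbb R$ define
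$$\nu(D,b)=\#\Bigl\{\text{nonnegative eigenvalues of }\begin{pmatrix}D&V\\V^*&-b\end{pmatrix}\Bigr\},\qquad\Theta(D)=\sum_i\arg\Bigl(-\frac mz-\lambda_i\Bigr).$$
Call $D$ *regular* if $\lambda_i-i/\rho\prec1$. The next lemma says that $\nu$ depends on a regular $D$ essentially through the single number $\Theta(D)$.

**Lemma 6.** *Let $(D,D')$ be a pair of regular matrices, independent of $V$, with $\Theta(D')-\Theta(D)\ge m^{-1/10}$ w.o.p. Let $b,b'$ be within $m^{-3}$ of $\Re z$. Then $\nu(D,b)\le\nu(D',b')$ w.o.p.*

*Proof.* Suppose that along a segment of Hermitian matrices the derivative is positive definite on the kernel at every point. Then eigenvalues cross zero only upwards, so the number of nonnegative ones cannot decrease.

We first adjust $b$. A kernel vector $(u,u')$ of our block matrix satisfies $Vu'=-Du$. The rows of $V$ with $|i|\le2m$ form a matrix whose least singular value is at least $1$ w.o.p., so $\|u'\|\le Cm\|u\|$. Therefore raising $D$ by $m^{-1/2}$ while changing $b$ by $O(m^{-3})$ cannot decrease $\nu$. Such a move changes $\Theta$ by $O(m^{-1/2})$. We may thus assume that $b=b'\ne0$ and
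$$\bar a:=(\Theta(D')-\Theta(D))/\pi\rho\ge cm^{-1/10}.$$

Let $H_0$ be a point of the segment $[D,D']$, and run process (II) with the columns of $V$. A kernel vector now has $u\ne0$ and $H_mu=0$. With $A=D'-D-\bar a$, it suffices to show that $\langle u,Au\rangle\prec m^{-1/6}\|u\|^2$. Set
$$w_j=\mathrm im^{1/3}-(m-j)/z,\qquad\Pi_j=-\Im R_j(w_j)\ge0,\qquad T_j=\operatorname{Tr}\Pi_jA\Pi_jA.$$
For a unit $u$ in the kernel of $H_m$ we have $\langle u,Au\rangle^2\le m^{2/3}T_m$. So it is enough to prove that $T_m\prec1/m$. As $T_m$ is Lipschitz in $H_0$, a fine net then extends the bound to the whole segment.

*Initial data.* For $\Im w\asymp|w|\asymp m$, regularity gives $\operatorname{Tr}R_0(w)=-\mathrm i\pi\rho+O_\prec(1/m)$, that is, $s_0(w)=z+O_\prec(1/m)$. By Lemma 4(a) with $\zeta=z$, we have $\Lambda_j\prec1/k_j$ along every line that starts at such a point, as long as $k_j\ge cm^{1/3}$.

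The derivative of $\Theta$ along $[D,D']$ is $-\Im\operatorname{Tr}R_0(-m/z)(D'-D)$, and the second derivative is $O_\prec(1/m)$. Hence $\|A\|\prec1$, and $\Phi(w)=\operatorname{Tr}R_0(w)A$ satisfies
$$\Im\Phi(-m/z)\prec1/m,\qquad\Phi'(w)\prec1/m .$$

*One step.* On any of these lines write $k=k_j$, $R=R_j(w_j)$ and $\hat R=R_j(w_{j+1})$. Then
$$\Delta:=R_{j+1}(w_{j+1})-R=\hat Rvv^*\hat R/S-R\hat R/z,\qquad 1/S=1/z+\xi/z^2+O_\prec(1/k).$$
The matrices $R$ and $\hat R$ commute, and $\hat R=(1+O(1/k))R$. For a matrix $B$ known at step $j$ put $\tilde B=|R|B|R|$ and $\sigma=\|\tilde B\|_{HS}+k^{-1/2}\operatorname{Tr}|\tilde B|$. Then
$$\operatorname{Tr}\Delta B=\frac{v^*\hat RB\hat Rv-\operatorname{Tr}\hat R^2B}z+\frac{\xi\operatorname{Tr}\hat R^2B}{z^2}+O_\prec(k^{-1/2}\sigma). \tag{8}$$
The first two terms form a martingale increment whose conditional $L^p$ norms are $O(\sigma)$.

*One resolvent.* For $B=A$ we have $\sigma\prec k^{-3/2}$. Summing (8) with Burkholder's inequality, we get
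$$\operatorname{Tr}R_j(w)A=\Phi(w-j/z)+O_\prec(1/k_j)\qquad\text{for }|w-w_j|\le\Im w_j/2 .$$
Apply Cauchy's estimate and the identity $\Im\hat R=-\Im w_{j+1}|\hat R|^2$. Since $\Im\Phi(w_{j+1}-j/z)\prec m^{-2/3}$ and $k\ge cm^{1/3}$, we find
$$|\operatorname{Tr}\hat R^2A|+\bigl|\operatorname{Tr}|\hat R|^2A\bigr|\prec m^{-1}+k^{-2}. \tag{9}$$

*Two resolvents.* With $B=A\Pi_jA\ge0$,
$$T_{j+1}-T_j=-2\Im\operatorname{Tr}\Delta B+\operatorname{Tr}(\Im\Delta)A(\Im\Delta)A .$$
By positivity, $\|\tilde B\|_{HS}\le\operatorname{Tr}\tilde B=T_j/\Im w_j$. So (8) applies to the first term with $\sigma\le CT_j/k$.

Now expand the second term, noting that $\|\tilde A\|_{HS}^2\asymp T_j/k^2$. Terms with two rank one factors are bounded multiples of products of two forms $v^*\hat R^{(*)}A\hat R^{(*)}v$. Each form differs by $O_\prec(\|\tilde A\|_{HS})$ from one of the traces in (9) or its conjugate. The other terms are bounded multiples of traces or quadratic forms of matrices with trace norm $O(\|\tilde A\|_{HS}^2)$. Altogether, $T_{j+1}-T_j$ is a martingale increment of size $O(T_j/k)$ plus
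$$O_\prec\bigl(T_jk^{-3/2}+m^{-2}+k^{-4}\bigr).$$

We have $T_0\le\|A\|^2\operatorname{Tr}\Pi_0^2\prec1/m$ and $\sum_j(m^{-2}+k_j^{-4})\le C/m$. Both $\sum k_j^{-3/2}$ and $(\sum k_j^{-2})^{1/2}$ are $O(m^{-1/6})$. Stop when $T_j$ first exceeds $L^\epsilon/m$. By Burkholder's inequality, w.o.p. this never happens. Hence $T_m\prec1/m$. $\square$

## The last rows

Let $z\in K$ be a level point of level $n$, and put $\psi=\psi_{n-m}$. Define an integer $J$ and a *phase* $\theta\in[0,1)$ by
$$\psi=\pi(J+M+\tfrac12+\theta)+m\varphi .$$
Let $D^x=\operatorname{diag}((i+x)/\rho)_{|i|\le M}$, and set
$$U=\sqrt\beta\,\bigl(\pi\mathcal N(z)-\psi+\pi\theta\bigr),\qquad U(x)=\sqrt\beta\,\bigl(\pi\nu(D^x,\Re z)-\pi(M+\tfrac12)-m\varphi\bigr).$$
The function $U(x)$ is nondecreasing. A diagonal congruence replaces $(D^x,\Re z)$ by $(\operatorname{diag}(i+x),\pi\cot\varphi)$, so the law of $U(x)$ depends only on $x,m,\varphi,\beta$.

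**Lemma 7.** *Let $\delta=m^{-1/10}$. W.o.p., conditionally on $H_{n-m}$, one can couple $U$ with $V$ so that*
$$U(\theta-\delta)\le U\le U(\theta+\delta)$$
*with probability $1-O(L^{-1/10})$. Moreover, for every $r>0$, $\mathbb E_{n-m}e^{r|U|}\le m^{C_r}$ w.o.p., where $C_r$ does not depend on $\varepsilon$.*

*Proof.* Put $E=2L\Re z$ and $s=s_{n-m}$. By (6),
$$s(E+w)=z+O_\prec(1/\Im w)\qquad\text{for }\Im w\ge cm,\ |w|\le CM. \tag{10}$$
As a function of $n$ and $E$, the centering $n(\varphi-\sin\varphi\cos\varphi)$ has partial derivatives $\varphi$ and $-\pi\rho$. Recall that $h\prec1$ and $\psi-\psi_0\prec1$. For $|x|\le CM$, the matrix $H_{n-m}$ therefore has $J+M-\rho x+O_\prec(1)$ eigenvalues $\ge E+x$.

Label its eigenvalues $E+\lambda_i$ increasingly, so that exactly $J$ labels exceed $M$. Then $D=\operatorname{diag}(\lambda_i)_{|i|\le M}$ is regular. Call the other eigenvalues *far*.

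The imaginary part of (10) at $w=\mathrm iM$ gives $\sum_{\rm far}\lambda_i^{-2}\le C/M$. Next take the real part at $w=\mathrm i\sqrt M$. By regularity and symmetry, the indices $|i|\le M$ contribute $O_\prec(M^{-1/2})$. Hence
$$E/L+\sum_{\rm far}\lambda_i^{-1}=\Re z+O_\prec(M^{-1/2}). \tag{11}$$

Let $\eta=\Im(-m/z)$. Expanding the far terms in the definition of $\psi$ and using (11), we get
$$\psi=\Theta(D)+\pi J-\eta\Re z+m\varphi+O_\prec(1/m).$$
On the other hand, the midpoint rule gives, for bounded $x$,
$$\Theta(D^x)=\pi(M+\tfrac12+x)+\eta\Re z+O(1/m).$$
Thus $\Theta(D^{\theta\pm\delta})-\Theta(D)=\pm\pi\delta+O_\prec(1/m)$.

Write $H_n-E$ in the eigenbasis of $H_{n-m}$, multiply the last $m$ rows and columns by $L^{-1/2}$, and take the Schur complement of the far block. By the law of inertia, $\mathcal N(z)-J$ is the number of nonnegative eigenvalues of
$$\begin{pmatrix}D&\tilde V\\\tilde V^*&-B\end{pmatrix},\qquad B=\frac EL-\frac{X'}{\sqrt L}+V_{\rm far}^*D_{\rm far}^{-1}V_{\rm far}.$$
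Here $X'$ is the last $m\times m$ block, while $\tilde V$ and $V_{\rm far}$ consist of the coordinates of the new columns in the eigenbasis. By (11) and the bounds on quadratic forms, $\|B-\Re z\|\prec mM^{-1/2}=m^{-4}$.

We now use Yurinskii's coupling [P, Chapter 10]. It states that a sum of independent centered vectors $\chi_a\in\mathbb R^d$ can be coupled to a Gaussian vector with the same mean and covariance so that their distance exceeds $3t$ with probability at most $Cy(1+|\ln y|)$, where $y=dt^{-3}\sum\mathbb E|\chi_a|^3$.

Given $H_{n-m}$, the columns of $\tilde V$ are independent sums of this kind, with standard covariance and $d=O(M)$. The bound on eigenvectors gives $\sum\mathbb E|\chi_a|^3\prec M^{3/2}L^{-1/2}$. Take $t=L^{-1/9}$, so that $my\prec m^{26}L^{-1/6}$. We obtain $\|\tilde V-V\|\le m^{-4}$ with conditional probability $1-O(L^{-1/10})$. Then
$$\nu(D-m^{-3},\Re z+m^{-3})\le\mathcal N(z)-J\le\nu(D+m^{-3},\Re z-m^{-3}),$$
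and Lemma 6 gives the first claim.

For the second claim we restart process (I) at level $n-m$, with $k_0=m$ and with $\zeta=s(E-m/z)=z+O_\prec(1/m)$. By (10) and Cauchy's estimate, $s'\prec m^{-2}$ near $E-m/z$. So the new initial error is
$$\Lambda_0=s(E-m/\zeta)-s(E-m/z)\prec m^{-2}.$$
The analytic function of $\zeta$ whose imaginary part is $\psi_0$ has derivative $-m\Lambda_0(\zeta)/\zeta^2$, which is $O_\prec(1)$ between $z$ and $\zeta$. Hence the new $\psi_0$ equals $\psi+O_\prec(1/m)$, and Lemma 4(b) applies. $\square$

## Proof of Theorem 2

We prove a conditional version. Let $z=z_1,z_2,\dots,z_d\in K$ be level points, where $z$ has level $n$ and the others have levels at least $n+L^\kappa$. Let $\gamma=\gamma_1$ range over a compact subset of $\mathbb R\setminus\{0\}$. Define $W^+$ as $W$ with the point $z_1$ omitted.

**Proposition 8.** *There is $\varepsilon_0>0$ such that for any $\varepsilon>0$, $L^\varepsilon\le m\le L^{\varepsilon_0}$ and $n'\le n-m^2$, w.o.p.*
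$$\mathbb E_{n'}\bigl[e^{\gamma h(z)}W_n^+\bigr]=(1+O(m^{-1/20}))\,c_\beta(\gamma,\varphi)\,n^{\gamma^2/2}\,e^{\gamma\sum_{j>1}\gamma_jG(z,z_j)}\,W_{n'}. \tag{12}$$
*Here $c_\beta\asymp1$, and $c_\beta$ is continuous in $\gamma$, uniformly for $z\in K$. For real $q$ with $|q|\le\beta^{-1/2}$, w.o.p.*
$$\bigl|\mathbb E_{n'}e^{(\gamma+\mathrm iq)h(z)}\bigr|\le C\Bigl(\Bigl(\frac m{n-n'}\Bigr)^{q^2/2}+m^{-1/20}\Bigr)\,\mathbb E_{n'}e^{\gamma h(z)}. \tag{13}$$

*Proof.* Put $a=\gamma+\mathrm iq$ and $g=g_{n-m}(z)$. By the definitions,
$$h(z)=g+U-\pi\sqrt\beta\,\theta+u_\varphi+O(m/L),\qquad u_\varphi=\sqrt\beta\bigl(\tfrac1\beta-\tfrac12\bigr)\bigl(\tfrac\pi2-\varphi\bigr).$$
By Lemma 7, there is $C_1$ with $\mathbb E_{n-m}e^{(|\gamma|+1)|U|}\le m^{C_1}$ w.o.p. Let $\langle x\rangle$ be the point nearest to $x$ in the interval with endpoints $\pm(2C_1+1)\ln m$. Set
$$Q_a(x)=\mathbb Ee^{a\langle U(x)\rangle},\qquad\bar Q_a=\int_0^1e^{-a\pi\sqrt\beta x}Q_a(x)\,dx .$$

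The function $Q_\gamma$ is monotone. After a permutation of indices, which preserves the law of $V$, the matrices $D^2$ and $D^{-1}$ differ in three entries. Hence $Q_\gamma\asymp\bar Q_\gamma$ on $[-1,2]$. Since $|e^{ax}-e^{ay}|\le C|e^{\gamma x}-e^{\gamma y}|$, the total variation of $Q_a$ there is $O(\bar Q_\gamma)$.

Replacing $U$ by $\langle U\rangle$ changes $\mathbb E_{n-m}e^{aU}$ by $O(m^{-C_1-1})$. If $\varepsilon_0$ is small, the failure of the coupling in Lemma 7 then costs no more than that. Moreover, $\mathbb E_{n-m}e^{\gamma U}\ge m^{-C_1}$ by Jensen's inequality, so the coupling forces $\bar Q_\gamma\ge cm^{-C_1}$. Therefore w.o.p.
$$\mathbb E_{n-m}e^{aU}=Q_a(\theta)+O\bigl(|Q_\gamma(\theta+\delta)-Q_\gamma(\theta-\delta)|+\bar Q_\gamma/m\bigr). \tag{14}$$

It remains to average over the phase. Write $\tilde{\mathbb E}[\,\cdot\,]=\mathbb E_{n'}[\,\cdot\;W_{n-m}/W_{n'}]$. Modulo $1$, the phase equals $g/(\pi\sqrt\beta)$ plus a constant. Also
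$$(G_{n-m}-G_{n'})(z,z)=\ln\frac{n-n'}m+O(1)\ge\ln m-C.$$
So Lemma 5 gives $\tilde{\mathbb E}e^{\mathrm iqg+2\pi\mathrm il\theta}=O(m^{-1/4})$ for $1\le|l|\le N=[m^{1/20}/3]$.

Let $P$ be a real function on the circle whose supremum norm and total variation are $O(1)$. It lies between two trigonometric polynomials $P_-\le P_+$ of degree $N$ with $\int(P_+-P_-)=O(1/N)$. For indicators of arcs these are Selberg's polynomials [M, Chapter 1], and the general case follows by superposition. Replacing $P$ by $P_-$ under $\tilde{\mathbb E}$ costs at most $\tilde{\mathbb E}(P_+-P_-)(\theta)=O(1/N)$. Hence
$$\tilde{\mathbb E}\bigl[e^{\mathrm iqg}P(\theta)\bigr]=\tilde{\mathbb E}\bigl[e^{\mathrm iqg}\bigr]\int_0^1P+O(m^{-1/20}).$$
Apply this to the main term of (14) and, with $q=0$, to its error term, whose integral is $O(\delta\bar Q_\gamma)$. We get
$$\tilde{\mathbb E}\bigl[e^{\mathrm iqg}e^{a(U-\pi\sqrt\beta\theta)}\bigr]=\bar Q_a\,\tilde{\mathbb E}e^{\mathrm iqg}+O(m^{-1/20}\bar Q_\gamma). \tag{15}$$
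For $d=1$, this and Lemma 5 give (13), because $|\bar Q_a|\le\bar Q_\gamma$.

Now take $q=0$. By (7), $W_n^+=(1+O_\prec(mL^{-\kappa/2}))W_{n-m}^+$. Furthermore,
$$G_{n-m}(z,z)=\ln\frac{2n\sin\varphi}m+O\Bigl(\frac mL\Bigr),\qquad G_{n-m}(z,z_j)=G(z,z_j)+O(mL^{-\kappa}).$$
For small $\varepsilon_0$, (15) therefore gives (12) with $c_\beta$ replaced by
$$c^{(m)}=(2\sin\varphi/m)^{\gamma^2/2}e^{\gamma u_\varphi}\bar Q_\gamma .$$

This positive number does not depend on $L$ or $|z|$, while the left side of (12) does not depend on $m$. Take $d=1$, $n'=0$, $|z|=1$ and $L=\lceil m^{2/\varepsilon_0}\rceil$. We obtain $c^{(m')}=(1+O(m^{-1/20}))c^{(m)}$ for $m\le m'\le m^2$. Hence $c^{(m)}=(1+O(m^{-1/20}))c_\beta$ for a positive limit $c_\beta$.

The bounds and the continuity pass from $c^{(m)}$ to $c_\beta$ by uniform convergence. Finally, $c^{(m)}$ depends on the laws of the entries only through $C_1$, and any two ensembles admit a common $C_1$. So $c_\beta$ is universal. $\square$

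To deduce Theorem 2, set $c_\beta(0,\varphi)=1$ and drop the points with $\gamma_j=0$. Order the levels as $0=n_0<n_1<\dots<n_d$. Apply (12) successively for $j=d,\dots,1$, to the points $z_j,\dots,z_d$ and with $n'=n_{j-1}$. $\square$

## Proof of Theorem 1

Fix $f\in C_c(\mathbb H)$ and $p\in(1,2)$ with $\gamma^2p<4$, and take $m=\lceil L^\varepsilon\rceil$ with $\varepsilon$ small. Let $F(z)$ and $\tilde F(z)$ be the two densities in the theorem, for one of the sequences. For $z$ of level $n$ put $F_k(z)=\mathbb E_{n-k}F(z)$, and define $\tilde F_k$ likewise. Let $W_n(z)$ be the one-point version of $W_n$. By (12), w.o.p.
$$F_k(z)=(1+O(m^{-1/20}))W_{n-k}(z),\qquad k\ge m^2. \tag{16}$$

*One level.* Let $\Gamma_n$ be the set of level points of $K$ of level $n$, with the measure $dx=2\,d\Re z$. We claim that for some $c>0$ and all $m^2\le k\le n$,
$$(k/L)^{1-1/p}\,\Bigl\|\int_{\Gamma_n}W_{n-k}\,dx\Bigr\|_p\le C(k/L)^c. \tag{17}$$

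Let $t$ run over the numbers $2^jk/L$, $j\ge0$, up to a constant. For $z\in\Gamma_n$, let $I_t(z)$ be the integral of $W_{n-k}$ over the set $\mathcal A$ of $z'\in\Gamma_n$ with $t/2<|z'-z|\le t$. For $j=0$ we drop the lower constraint. By subadditivity of $x^{p-1}$,
$$\Bigl(\int_{\Gamma_n}W_{n-k}\,dx\Bigr)^p\le\sum_t\int_{\Gamma_n}W_{n-k}(z)\,I_t(z)^{p-1}dx .$$

Put $l=\max(0,n-tL)$. For $z'\in\mathcal A$, both $|Lz\bar z'-l|$ and $|Lz\bar z'-(n-k)|$ are of order $tL$. So $(G_{n-k}-G_l)(z,z')=O(1)$, and Lemma 5 gives w.o.p.
$$\mathbb E_lW_{n-k}(z)\le CW_l(z),\qquad\mathbb E_l\bigl[W_{n-k}(z)W_{n-k}(z')\bigr]\le CW_l(z)W_l(z').$$
Hölder's inequality in the form $\mathbb E_l[WI^{p-1}]\le(\mathbb E_lW)^{2-p}(\mathbb E_l[WI])^{p-1}$ now shows that
$$\mathbb E\bigl[W_{n-k}(z)I_t(z)^{p-1}\bigr]\le C\,\mathbb E\Bigl[W_l(z)\Bigl(\int_{\mathcal A}W_l\,dx\Bigr)^{p-1}\Bigr]\le Ct^{p-1}\sup_{z'}\mathbb EW_l(z')^p .$$
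By Lemma 5, the supremum is at most $Ct^{-\gamma^2p(p-1)/2}$. So the $p$th power of the left side of (17) is at most
$$C(k/L)^{p-1}\sum_tt^{(p-1)(1-\gamma^2p/2)}.$$
Since $\gamma^2p<4$, this proves (17).

*Summing over levels.* Let $0\le k<k'$. The contribution of level $n$ to $\int f(F_k-F_{k'})\,d^2z$ is determined by the first $n$ steps, and it is annihilated by $\mathbb E_{n-k'}$. Along each residue class of $n$ modulo $k'$, these contributions are thus martingale differences $d_j$, and there are $O(L/k')$ of them. They satisfy $\mathbb E|\sum d_j|^p\le2\sum\mathbb E|d_j|^p$, see [BE]. Each level occupies a strip of width $O(1/L)$, so
$$\Bigl\|\int f(F_k-F_{k'})\,d^2z\Bigr\|_p\le C(k'/L)^{1-1/p}\max_n\Bigl\|\int_{\Gamma_n}F_k\,dx\Bigr\|_p. \tag{18}$$

For $m^2\le k<k'\le2k$, the right side is $O((k/L)^c)$ by (16) and (17). For $k=0$ and $k'=m^2$, use (12) with the exponents $\gamma$ and $p\gamma$. It gives $\mathbb E_{n-m^2}F^p\le Cm^4W_{n-m^2}^p$ w.o.p. By the conditional Minkowski inequality, the right side of (18) is then $O(m^4(m^2/L)^c)$, which is $O(L^{-c/2})$ for small $\varepsilon$. Summing over dyadic scales,
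$$\Bigl\|\int f(F-F_k)\,d^2z\Bigr\|_p\le C(k/L)^c+CL^{-c/2}. \tag{19}$$

*The largest scale.* From now on $\delta$ denotes a small constant independent of $L$. Take $k=[\delta L]$, $y=|z|^2-\delta$ and $w=z+y/z$. Up to an additive constant, $g_{n-k}(z)$ is a linear statistic of $L^{-1/2}X(\mathbf a[n-k])$. Its test function converges smoothly to $\sqrt\beta\arg(w-x)$.

We check that (1) extends to such functions. Let $\mathcal X=L^{-1/2}X(B)$ with $|B|=O(L)$. Setting its $(i,j)$ entry $x$ to zero changes $\operatorname{Tr}e^{\mathrm iu\mathcal X}$ by at most $C|ux|(|\mathcal U_{ij}|+|\mathcal U_{ji}|)+C|ux|^2$. Here $\mathcal U$ is the modified exponential, which is independent of $x$ and within $C|ux|$ of the unitary matrix $e^{\mathrm iu\mathcal X}$. The Efron–Stein inequality thus bounds the variance of this trace by $C(1+u^4)$.

By Fourier inversion, $\operatorname{Var}\operatorname{Tr}P(\mathcal X)\le C\|P\|_{C^3}^2$ for $P$ supported in a fixed interval. Since $\|\mathcal X\|\le C$ w.o.p., see [BK], polynomial approximation extends (1) as required.

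Consequently, $g_{n-k}(z)-\mathbb Eg_{n-k}(z)$ converges to
$$\mathfrak h^\delta(z)=\frac1\pi\int_{-2\sqrt y}^{2\sqrt y}\frac{\Im w}{|w-x|^2}\,\mathfrak h(\Omega(x,y))\,dx,$$
jointly over $z$, $\delta$ and the sequences of the family, and jointly with (1). Lemma 5 with $n'=0$ shows that $\mathbb Eg_{n-k}(z)\to0$ and $G_{n-k}(z,z)\to\mathbb E\mathfrak h^\delta(z)^2$. It also bounds $\mathbb EW_{n-k}(z)^2$ for fixed $\delta$. Hence $\int fW_{n-k}\,d^2z$ is approximated in $L^2$, uniformly in $L$, by averages over finitely many independent random points. Together with (16), this gives
$$\int fF_k\,d^2z\longrightarrow\mu_\delta(f):=\int f\exp\bigl(\gamma\mathfrak h^\delta-\tfrac{\gamma^2}2\mathbb E(\mathfrak h^\delta)^2\bigr)\,d^2z$$
in the same joint sense.

By (19) and Fatou's lemma, $\mu_\delta(f)$ is Cauchy in $L^p$ as $\delta\to0$. The covariance of $\mathfrak h^\delta(z)$ with $(\mathfrak h,u)$ is a Poisson average of $Gu$, and it tends boundedly to $Gu(z)$. So the limit of $\mu_\delta(f)$ satisfies (2). The exponentials in (2) separate the functions of $\mathfrak h$ that lie in $L^p$, so this limit is $\mu^\gamma(f)$. In view of (19), the theorem is proved for the first measure.

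*Level sets.* It remains to show that $\int f(\tilde F-F)\,d^2z\to0$ in $L^1$. Let $k=[L^{1-\delta}]$ or $k=n$, and write $g=g_{n-k}(z)$. Let $\tilde{\mathbb P}$ be the conditional law given the first $n-k$ steps, tilted by $e^{\gamma h(z)}$.

Apply (12) with $d=1$ and the exponents $\gamma+s/\sqrt{\ln k}$, where $s$ runs over a grid of mesh $1/L$ in $[-1,1]$. Recall that $\ln n-G_{n-k}(z,z)=\ln k+O(1)$. It follows that, w.o.p., the Laplace transform of $(h(z)-g-\gamma\ln k)/\sqrt{\ln k}$ under $\tilde{\mathbb P}$ is $e^{s^2/2}+o(1)$. So this variable is asymptotically standard normal.

The height takes values in a shifted lattice of step $\pi\sqrt\beta$, and (13) bounds its characteristic function on the whole dual interval $|q|\le\beta^{-1/2}$. Fourier inversion gives, w.o.p. and uniformly over lattice points $x$,
$$\tilde{\mathbb P}\{h(z)=x\}=\frac{\pi\sqrt\beta}{\sqrt{2\pi\ln k}}\Bigl(e^{-(x-g-\gamma\ln k)^2/(2\ln k)}+o(1)\Bigr).$$
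Multiply by $e^{-\gamma x}\,\mathbb E_{n-k}e^{\gamma h(z)}$ and sum over $x/\gamma\ge\ln L$. The weights $e^{-\gamma x}$ decay geometrically away from $x=\gamma\ln L$.

For $k=n$ we have $g=0$, and we obtain
$$\mathbb P\{h(z)/\gamma\ge\ln L\}\asymp L^{-\gamma^2}(\ln L)^{-1/2}\,\mathbb Ee^{\gamma h(z)}.$$
Hence $\tilde F\le C\sqrt{\ln L}\,F$. Since (18) holds for $\tilde F$ too, so does (19), with an extra factor $\sqrt{\ln L}$.

For $k=[L^{1-\delta}]$, both versions of (19) tend to zero. Dividing the sum for this $k$ by the sum for $k=n$, we find that w.o.p.
$$\tilde F_k=F_k\Bigl((1-\delta)^{-1/2}e^{-(g-\gamma\delta\ln L)^2/(2\ln k)}+o(1)\Bigr).$$
Lemma 5 with the exponents $\gamma\pm(\delta\ln L)^{-1/2}$ gives $\mathbb E[W_{n-k}(g-\gamma\delta\ln L)^2]\le C\delta\ln L$ for large $L$. By (16), $\mathbb E|\tilde F_k-F_k|\le C\delta+o(1)$ uniformly in $z$. Letting $\delta\to0$ completes the proof. $\square$

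## Proof of Corollary 3

By monotonicity of $\mathcal N$, the extremes of $h$ are controlled up to $O(1)$ by its values at the $O(L^2)$ level points near $K$ with $\Re z\in L^{-1}\mathbb Z$. By (12) with $d=1$, $n'=0$ and $\gamma=\pm2$, each of these values exceeds $(2+\epsilon)\ln L$ in modulus with probability $O(L^{-2-2\epsilon})$. This gives the upper bound on $|h|$.

For $0<|\gamma|<2$, the measure $\mu^\gamma$ almost surely charges the interior of $K$. By Theorem 1, the set $\{h/\gamma\ge\ln L\}$ meets $K$ with probability tending to one. Now let $\gamma\to\pm2$. $\square$

## The Barnes function

In the Hermitian case, universality lets us read the constant off GUE. Let $\mathsf G$ denote the Barnes function.

**Proposition 9.** *We have*
$$c_2(\gamma,\varphi)=\bigl|\mathsf G(1+\mathrm i\gamma/\sqrt2)\bigr|^2\,(2\sin\varphi)^{3\gamma^2/2}.$$

*Proof.* Take the jump parameter $\mathrm i\gamma/\sqrt2$ and the location $\cos\varphi$ in [IK, Theorem 1.1]. In our notation that theorem states that for GUE
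$$\mathbb Ee^{\gamma h(z)}=(1+o(1))\,\bigl|\mathsf G(1+\mathrm i\gamma/\sqrt2)\bigr|^2(8n\sin^3\varphi)^{\gamma^2/2}.$$
Compare this with Theorem 2 for $d=1$. $\square$
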